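\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fr}{frac}

\begin{document}
\title[Height-offset variables for tilted height functions]{Height-offset variables and localization of tilted height functions at all temperatures}
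\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sheffield conjectured that integer-valued height functions with convex interactions on $\Z^d$, $d\ge3$, are localized at every slope. Adhikari, Gheissari and Peled recently proved this at low temperature for slopes with two vanishing coordinates. We prove it for all such slopes at every temperature, for a class of interactions that contains the SOS model and the discrete Gaussian model. In particular, these models are localized on $\Z^3$ at every slope $(0,0,s)$ with $s\in\R$. Following the construction of Henning and K\"ulske on trees, we obtain a height-offset variable from spatial averages with summable increments, and use it to pin the gradient measure at infinity. Reflection positivity alone misses summability by a logarithm. We remove the divergence by showing that box averages of two independent surfaces essentially never cross.
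\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A random interface can be described through its heights or through its increments. Gibbs measures do the former, and gradient Gibbs measures (GGMs), which go back to Funaki and Spohn \cite{FuSp97}, do the latter. A slope is called \emph{localized} if some ergodic GGM of that slope is the law of the increments of a proper Gibbs measure.

For general accounts of localization we refer to \cite{Sh05,Ve06}. The best studied integer-valued examples are the solid-on-solid (SOS) model and the discrete Gaussian model. On $\Z^2$ both delocalize at high temperature \cite{FrSp81}; see \cite{LaOt24} for the SOS model with a slope. On $\Z^d$ with $d\ge3$ both are localized at slope zero at all temperatures \cite{BFL82,GoMa82}.

Sheffield \cite[Section 10.2.2]{Sh05} conjectured that for $d\ge3$ \emph{every} slope is localized. A slope creates a positive density of infinite steps, and the correlation inequalities used at slope zero are lost. The first general result is due to Adhikari, Gheissari and Peled \cite{AGP26}. They prove localization when two coordinates of the slope vanish and the interactions in these two \emph{flat directions} are even and at sufficiently low temperature. In that regime each plane spanned by the flat directions has a dominant height. At high temperature an isolated plane is rough, so localization has to come from the interaction between planes, that is, from the directions in which the slope destroys reflection symmetry.

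Height-offset variables (HOVs) \cite{Sh05} give a way to prove localization without finding a dominant height. An HOV is a tail-measurable function that follows global shifts of the heights. Subtracting its integer part, or \emph{pinning at infinity}, turns a GGM into a Gibbs measure. After an example of Lammers and Toninelli \cite{LaTo24}, Henning and K\"ulske \cite{HeKu24} constructed HOVs on regular trees with no condition on the temperature. Their idea is to average the heights over growing spheres and to show that the fluctuations added from one sphere to the next are summable. We follow this plan on $\Z^d$. The spheres are replaced by very flat boxes, and the martingale property available on trees is replaced by the estimates described below.

\medskip
\paragraph{\textbf{Main results 1: Bounded fluctuations at all temperatures}}
Theorem \ref{thm:torus} bounds all moments of the deviation from the tilted plane on tori, for any slope with two vanishing coordinates. The main hypothesis is that the transfer operators in the flat directions have positive Fourier transforms. It holds for the interactions $\beta|k|^p$ with $1\le p\le2$, for every $\beta>0$.

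To see the difficulty, let $d=3$ and average the heights over an $R\times R\times m$ box. By Gaussian domination in the flat directions, this average differs from the average over one column of the box by a variable of variance $O(m^{-1}\log R)$. On the other hand, planes at distance $m$ can only be guaranteed to interact when $\log R$ is at least of order $m$. Each doubling of $m$ thus appears to contribute a fluctuation of order one.

The gain comes from Proposition \ref{pro:cross}: the averages of two independent surfaces over two stacked boxes are ordered in the same way, up to a small error. Its proof uses the fact that the overlap of the two surfaces is concentrated, although the surfaces themselves are not yet known to be. The ordering forces the increment between the boxes to be almost deterministic whenever $m$ times the slope is close to an integer. Continued fractions supply enough such $m$ for every slope.

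\medskip
\paragraph{\textbf{Main results 2: Existence of HOVs and localized slopes}}
Theorem \ref{thm:main} constructs an ergodic GGM of the prescribed slope together with an HOV. This settles the two-flat-direction case of Sheffield's conjecture for our class of interactions. The offset is non-degenerate for non-integer slopes, so the pinned measure is not extreme.

We do not resolve the conjecture for general slopes. Also, the low-temperature results of \cite{AGP26} allow more general interactions, including hard constraints, and give uniqueness and exponential decay of correlations. We make no claim on these points.

Several tools are taken from earlier work. Gaussian domination is due to Fr\"ohlich, Simon and Spencer \cite{FSS76}, and reflections in only some of the directions were used in \cite{ShVi07,AGP26}. We use Sheffield's cluster swapping \cite{Sh05} in the form of an Edwards--Sokal coupling \cite{EdSo88}. Proposition \ref{pro:arms} is a two-arm estimate in the tradition of \cite{AKN87,Ce15}. Concentration of overlaps in monotone systems appears in \cite{Ch15}. The passage from non-crossing to a circle rotation is the basic mechanism of Aubry--Mather theory \cite{Ba88}; see also \cite[Section 8.7]{Sh05} and \cite{AGP26}.

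Section \ref{sec:results} contains the definitions and statements. The proofs are in Section \ref{sec:proofs}, and Section \ref{sec:app} checks the hypotheses for specific models. Two standard arguments are placed in the Appendix.

\section{Definitions and main results}\label{sec:results}
\subsection{Preliminary definitions}
Let $d\ge3$ and let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. An edge $e=(x,x+e_i)$ is said to have direction $i$.

\medskip
\paragraph{\textbf{Heights and gradients}}
Let $\Omega=\Z^{\Z^d}$. For $\varphi\in\Omega$ and $e=(x,x')$ put $\nabla_e\varphi=\varphi_{x'}-\varphi_x$. A gradient configuration is an element of $\Omega/\Z$, that is, a height configuration modulo additive integer constants. Translations act by $(\theta_v\varphi)_x=\varphi_{x+v}$.

\medskip
\paragraph{\textbf{Transfer operators and Gibbs measures}}
For $1\le i\le d$ let $V_i:\Z\to[0,\infty)$ be an interaction, normalized by $\min V_i=0$, and let $Q_i=e^{-V_i}$ be its transfer operator. We write $V_e=V_i$ and $Q_e=Q_i$ if $e$ has direction $i$.

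\begin{assumption}\label{ass}\mbox{}
\begin{enumerate}[a)]
\item Each $V_i$ is convex: $V_i''(k):=V_i(k+1)-2V_i(k)+V_i(k-1)\ge0$. There are $p\ge1$ and $c,C>0$ with $c|k|^p-C\le V_i(k)\le C(|k|^p+1)$ for all $i$ and $k$.
\item For $i=1,2$ the interaction $V_i$ is even, and $\hat Q_i(\xi):=\sum_kQ_i(k)e^{\mathrm{i}k\xi}>0$ for all $\xi\in\R$.
\end{enumerate}
\end{assumption}

For finite $\Lambda\subset\Z^d$, the kernel $\gamma_\Lambda$ keeps the heights outside $\Lambda$ and resamples those inside with probability proportional to $\prod_eQ_e(\nabla_e\varphi)$, the product being over the edges touching $\Lambda$. It commutes with the addition of constants, so it also acts on $\Omega/\Z$. A probability measure invariant under all $\gamma_\Lambda$ is a \emph{Gibbs measure} if it lives on $\Omega$ and a \emph{GGM} if it lives on $\Omega/\Z$. A translation-invariant GGM $\nu$ has \emph{slope} $s\in\R^d$ if $\nu(\varphi_{e_i}-\varphi_0)=s_i$ for all $i$. As in \cite{AGP26}, the slope $s$ is \emph{localized} if there is a Gibbs measure whose gradient law is translation invariant, ergodic and of slope $s$.

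\medskip
\paragraph{\textbf{Pinning at infinity}}
\begin{defn}
A \emph{height-offset variable} for a GGM $\nu$ is a tail-measurable function $H:\Omega\to[-\infty,\infty]$ that satisfies $H(\varphi+k)=H(\varphi)+k$ for $k\in\Z$ and is finite $\nu$-almost surely. The \emph{pinned measure} $\mu^H$ is the law of $\varphi-\lfloor H(\varphi)\rfloor$ under $\nu$.
\end{defn}

Neither the finiteness of $H$ nor $\varphi-\lfloor H(\varphi)\rfloor$ depends on the representative $\varphi$. The following fact is due to Sheffield \cite{Sh05}; see \cite{LaTo24,HeKu24} for trees. Its proof is recalled in the Appendix.

\begin{thm}[Gibbs property of the pinned measure]\label{thm:pin}
If $H$ is an HOV for a GGM $\nu$, then $\mu^H$ is a Gibbs measure with gradient law $\nu$.
\end{thm}

\subsection{Result: Moment bounds on tilted tori}
Let $L\ge4$ be even and $u\in L^{-1}\Z^d$. Set
\[
\Omega_{L,u}=\{\varphi\in\Omega:\ \varphi_{x+Le_i}=\varphi_x+Lu_i\text{ for all }x,i\}.
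\]
The gradient of $\varphi\in\Omega_{L,u}$ is a function on the edges of the torus $(\Z/L\Z)^d$. Let $\nu_{L,u}$ be the probability measure on $\Omega_{L,u}/\Z$ with weights $\prod_eQ_e(\nabla_e\varphi)$, the product being over the torus edges. It is translation invariant, and hence $\varphi_x-\varphi_0$ has mean $u\cdot x$.

\begin{thm}[Bounded fluctuations]\label{thm:torus}
Let $d\ge3$ and let Assumption \ref{ass} hold. For all $M<\infty$ and $r\ge2$ there is $C<\infty$ such that, for every even $L\ge4$ and every $u\in L^{-1}\Z^d$ with $u_1=u_2=0$ and $|u|_\infty\le M$,
\[
\big\|\varphi_x-\varphi_0-u\cdot x\big\|_{L^r(\nu_{L,u})}\le C\Big(1+\frac{|x_3|+\dots+|x_d|}{\log L}\Big)\qquad\text{for all }x\in\Z^d.
\]
\end{thm}

\subsection{Result: Pinning at infinity for slopes with two vanishing coordinates}
Let $H_n(\varphi)$ be the average of $\varphi$ over $\Lambda_n=\{-n,\dots,n\}^d$, and let $H=\limsup_nH_n$.

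\begin{thm}[Existence of an HOV, localization, loss of extremality]\label{thm:main}
Let $d\ge3$, let Assumption \ref{ass} hold, and let $s\in\R^d$ satisfy $s_1=s_2=0$. There is an ergodic GGM $\nu$ of slope $s$ with the following properties.
\begin{enumerate}[a)]
\item \textbf{Existence.} The sequence $H_n-\varphi_0$ converges $\nu$-almost surely and in $L^r(\nu)$ for all $r<\infty$. Thus $H$ is an HOV for $\nu$.
\item \textbf{Localization.} The slope $s$ is localized. The Gibbs measure $\mu^H$ satisfies
\[
\sup_{x\in\Z^d}\mu^H\big(|\varphi_x-s\cdot x|^r\big)<\infty\qquad\text{for all }1\le r<\infty.
\]
\item \textbf{Loss of extremality.} We have $H\circ\theta_v=H+s\cdot v$ almost surely. If $s\notin\Z^d$, then $\mu^H$ is not extreme. If $s$ has an irrational coordinate, then $H$ is uniform on $[0,1)$ under $\mu^H$, and $\mu^H$ has uncountably many extreme components.
\end{enumerate}
\end{thm}

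The new content lies in a) and b). That localization has consequences of type c) is known from \cite[Section 8.7]{Sh05}.

\section{Proofs}\label{sec:proofs}
We first prove two a priori estimates for a single surface. We then compare two independent surfaces and deduce that their box averages do not cross. The last three subsections turn this into Theorems \ref{thm:torus} and \ref{thm:main}.

Up to Subsection \ref{sub:sum}, we fix $L,u,M$ as in Theorem \ref{thm:torus}. Under $\PP$, the configurations $\varphi$ and $\varphi'$ are independent with law $\nu_{L,u}$, and $\|\cdot\|_r$ is the $L^r$-norm, $r\ge2$. Constants may depend on $d$, the interactions, $M$, and the exponents $r$ and $N$ where these occur. They never depend on $L$ or $u$. For $y\in\Z^2$ and $z\in\Z$ we write $(y,z)$ for the site $y_1e_1+y_2e_2+ze_3$.

\subsection{Reflections in the flat directions control overlaps}
Assumption \ref{ass}b) enters only through the next lemma, which is proved in the Appendix.

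\begin{lemma}[Gaussian domination]\label{lem:GD}
For all real coefficients $(a_e)$ indexed by the torus edges of directions $1$ and $2$, we have $\|\sum_ea_e\nabla_e\varphi\|_r\le C(\sum_ea_e^2)^{1/2}$.
\end{lemma}

For a finitely supported probability vector $\rho$ on $\Z$, with Euclidean norm $|\rho|$, put $\varphi^\rho(y)=\sum_z\rho(z)\varphi_{(y,z)}$. Let $\Pi_R=\{0,\dots,R-1\}^2$. For functions on $\Pi_R$ we denote the spatial average by $\av_R$, and set
\[
\cov_R(f,g)=\av_R(fg)-\av_R(f)\av_R(g).
\]

\begin{pro}\label{pro:flat}
Let $2\le R\le L$, and let each of $\rho,\rho'$ be supported on at most $L$ consecutive integers. Then:
\begin{enumerate}[a)]
\item $\|\varphi^\rho(y)-\varphi^\rho(0)\|_r\le C|\rho|\sqrt{\log R}$ for all $y\in\Pi_R$;
\item $\|\cov_R(\varphi^\rho,\varphi'^{\rho'})\|_r\le C|\rho|\,|\rho'|$.
\end{enumerate}
\end{pro}

The absence of a logarithm in b) is essential for what follows.

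\begin{proof}
a) The effective resistance between two vertices of the grid $\Pi_R$ is at most $C\log R$. So there is a unit flow $a$ from $0$ to $y$ with $\sum_ea_e^2\le C\log R$. Apply Lemma \ref{lem:GD} with the coefficients $\rho(z)a_e$ in the plane of index $z$.

b) The graph Laplacian of $\Pi_R$ has an orthonormal eigenbasis $(f_\alpha)_{\alpha\in\Pi_R}$, with $f_0$ constant and eigenvalues
\[
E_\alpha=4\sin^2\frac{\pi\alpha_1}{2R}+4\sin^2\frac{\pi\alpha_2}{2R}\ge\frac{4|\alpha|^2}{R^2}.
\]
Let $f=\sum_{\alpha\ne0}c_\alpha f_\alpha$ and $g=\sum_{\alpha\ne0}c_\alpha f_\alpha/E_\alpha$. Then $\langle\varphi^\rho,f\rangle=\langle\nabla\varphi^\rho,\nabla g\rangle$, and Lemma \ref{lem:GD} gives
\begin{equation}\label{eq:mode}
\|\langle\varphi^\rho,f\rangle\|_r^2\le C|\rho|^2\sum_{\alpha\ne0}c_\alpha^2/E_\alpha.
\end{equation}
With $c_\alpha=\langle\varphi'^{\rho'},f_\alpha\rangle$ we have $\cov_R(\varphi^\rho,\varphi'^{\rho'})=R^{-2}\langle\varphi^\rho,f\rangle$. Apply \eqref{eq:mode} conditionally on $\varphi'$, then the triangle inequality in $L^{r/2}$, and then \eqref{eq:mode} to each $c_\alpha$. This yields
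\[
\|\cov_R(\varphi^\rho,\varphi'^{\rho'})\|_r^2\le\frac{C|\rho|^2}{R^4}\sum_{\alpha\ne0}\frac{\|c_\alpha\|_r^2}{E_\alpha}\le C|\rho|^2|\rho'|^2\sum_{\alpha\in\Z^2\setminus\{0\}}|\alpha|^{-4}.\qedhere
\]
\end{proof}

\subsection{Submodularity gives exponential moments for the gradients}
In the tilted directions we have no reflection positivity, and we use convexity instead. Let $k_i$ be the largest minimizer of $V_i$. Note that $V_i''(k_i)>0$.

\begin{pro}\label{pro:exp}
Let $\Gamma$ be a subtree of $\Z^d$ with $|\Gamma|\ge1$ edges whose vertices project injectively to the torus. Then
\[
\E\exp\Big(c\sum_{e\in\Gamma}|\nabla_e\varphi|^p\Big)\le C^{|\Gamma|}.
\]
In particular, $\|\nabla_e\varphi\|_r\le C$ for every edge $e$.
\end{pro}

\begin{proof}
\textbf{One edge.} The configuration $\lfloor u\cdot x\rfloor$ shows that the torus partition function is at least $e^{-CL^d}$. With $V_i/2$ in place of $V_i$ it is at most $e^{CL^d}$, as one sees by keeping only the edges of a spanning tree. Jensen's inequality and translation invariance give $\E V_e(\nabla_e\varphi)\le C$. Hence, with probability at least $1/2$, the heights at the neighbors of a given vertex lie in an interval of bounded length. Resampling the height at that vertex shows that
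\begin{equation}\label{eq:fe}
\PP(\nabla_e\varphi=k_i\pm1)\ge c_0>0
\end{equation}
for both signs and every edge $e$ of direction $i$.

\textbf{A tangent inequality.} Let $U$ be the vertex set of $\Gamma$. For $t\in\Z^U$ let $\pi(t)>0$ be the probability that $\varphi-t$ is constant on $U$, and write
\[
f(t):=-\log\pi(t)=\sum_{e\in\Gamma}V_e(\nabla_et)+g(t).
\]
Up to a constant factor, $e^{-g}$ is the product of the remaining edge weights, summed over the heights outside $U$. By convexity this product is log-supermodular. Summing out variables preserves log-supermodularity, by the four functions theorem \cite{AhDa78}. Thus $g(t\vee t')+g(t\wedge t')\le g(t)+g(t')$. Moreover, $g$ is invariant under adding constants.

For $t,t'\in\Z^U$ put $A_k=\{t-t'\ge k\}$ and $t^{(k)}=t\wedge(t'+k)$. The configurations $t^{(k)}$ and $t'+k-1$ have minimum $t^{(k-1)}$ and maximum $t'+k-1+\one_{A_k}$. Therefore
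\[
g(t^{(k)})-g(t^{(k-1)})\ge g(t'+\one_{A_k})-g(t').
\]
Both sides vanish for large $|k|$, and the left sides sum to $g(t)-g(t')$. (This is a standard step in discrete convex analysis \cite{Mu03}.) Adding the edges of $\Gamma$, we obtain
\begin{equation}\label{eq:tangent}
f(t)\ge f(t')+\sum_{k\in\Z}\big[f(t'+\one_{A_k})-f(t')\big]+\sum_{e\in\Gamma}b_e(\nabla_et,\nabla_et'),
\end{equation}
where
\[
b_e(n,n')=V_e(n)-V_e(n')-|n-n'|\big[V_e(n'+\operatorname{sgn}(n-n'))-V_e(n')\big]\ge0.
\]
If $e$ has direction $i$, then $b_e(n,k_i-1)\ge V_e(n)$ for $n\ge k_i$, and $b_e(n,k_i+1)\ge V_e(n)$ for $n\le k_i$. By \eqref{eq:fe}, $\E\, b_e(n,\nabla_e\varphi)\ge c_0V_e(n)$ for every $n$.

\textbf{Averaging.} Fix $t$ and $x_0\in U$, and let $t'=(\varphi_x-\varphi_{x_0})_{x\in U}$. Let $N_k$ be the number of sites where $t-t'\in\{k-1,k\}$, so that $\sum_kN_k=2|U|$. For fixed $k$, the image $t'+\one_{A_k}$ determines this set of sites and determines $t'$ outside it. Each image thus has at most $2^{N_k}$ preimages. All images have the same value at $x_0$, so their $\pi$-values sum to at most one. Consequently
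\[
w_k:=2^{-N_k}\,\pi(t'+\one_{A_k})/\pi(t')\qquad\text{satisfies}\qquad\E w_k\le1.
\]
The $k$th bracket in \eqref{eq:tangent} is at least $1-w_k-N_k\log2$. We have $w_k=1$ unless $\min(t-t')\le k\le\max(t-t')+1$, and the length of this range is integrable. Hence
\[
\sum_k\E(1-w_k)_-\le\sum_k\E(1-w_k)_+<\infty,
\]
so that $\sum_k(1-w_k)$ is integrable with nonnegative mean. Drop $f(t')\ge0$ from \eqref{eq:tangent} and take expectations. The result is
\[
\pi(t)\le4^{|U|}\exp\Big(-c_0\sum_{e\in\Gamma}V_e(\nabla_et)\Big).
\]
Summing over the gradients on $\Gamma$ and using Assumption \ref{ass}a) finishes the proof.
\end{proof}

\subsection{Distinct swap clusters rarely meet twice}\label{sub:arms}
Fix an integer $m\ge2$. Given the independent gradient configurations $\varphi,\varphi'$, choose their representatives so that $\min(\varphi_0,\varphi_0')=0$ and $\varphi_0-\varphi_0'$ is an independent uniform element of $\{-m^2,\dots,m^2\}$. The difference $\Delta=\varphi-\varphi'$ is a function on the torus. Put $\varphi^\vee=\varphi\vee\varphi'$, $\varphi^\wedge=\varphi\wedge\varphi'$ and $I_x=\{\varphi^\wedge_x,\dots,\varphi^\vee_x-1\}$. For $e=(x,x')$, telescoping gives
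\begin{equation}\label{eq:J}
\begin{split}
J_e&:=V_e(\varphi^\vee_{x'}-\varphi^\wedge_x)+V_e(\varphi^\wedge_{x'}-\varphi^\vee_x)-V_e(\nabla_e\varphi^\vee)-V_e(\nabla_e\varphi^\wedge)\\
&\phantom{:}=\sum_{a\in I_x}\sum_{b\in I_{x'}}V_e''(b-a)\ \ge\ 0.
\end{split}
\end{equation}
Given the heights, declare the torus edges open independently, with probabilities $(1-e^{-J_e})\one_{\{\Delta_x\Delta_{x'}>0\}}$. Let $\omega$ be the set of open edges and $\bP$ the joint law of $(\varphi,\varphi',\omega)$. The connected components of $\omega$ are called \emph{clusters}.

The joint weight is a product over edges. The factor of $e$ is $Q_e(\nabla_e\varphi^\vee)Q_e(\nabla_e\varphi^\wedge)$, multiplied by $e^{-J_e}$ if $e$ is closed and by $(1-e^{-J_e})\one_{\{\Delta_x\Delta_{x'}>0\}}$ if $e$ is open. The constraint at the origin involves only $\varphi^\vee$ and $\varphi^\wedge$. With $\cG=\sigma(\varphi^\vee,\varphi^\wedge,\omega)$, we conclude:
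\begin{equation}\label{eq:signs}
\text{given $\cG$, the signs of $\Delta$ on the clusters in $\{\Delta\ne0\}$ are independent and uniform.}
\end{equation}

The \emph{column} over $y\in\Z^2$ is $\{(y,z):0\le z<2m\}$. For sites $v,w$ let $T_y(v,w)$ be the event that their clusters are distinct and both meet the column over $y$.

\begin{pro}\label{pro:arms}
There is an integer $A\ge2$, independent of $m$, such that the following holds whenever $2^{Am}\le R\le L/2$. If $v,w$ lie in the column over some $y_0\in\Pi_R$, then
\[
R^{-2}\sum_{y\in\Pi_R}\bP(T_y(v,w))\le4e^{-m}.
\]
\end{pro}

\begin{proof}
Write $T_y=T_y(v,w)$. The edges touching the column over $y$ form a tree $\Gamma_y$ with at most $4dm$ vertices. Those of its vertices that are not in the column are called \emph{outer}. Define
\[
G_y=\Big\{\sum_{e\in\Gamma_y}\big(|\nabla_e\varphi^\vee|^p+|\nabla_e\varphi^\wedge|^p\big)\le Km\Big\},\qquad
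P_y=\{\Delta\ge0\text{ at all vertices of }\Gamma_y\}.
\]
Both $|\nabla_e\varphi^\vee|$ and $|\nabla_e\varphi^\wedge|$ are at most $\max(|\nabla_e\varphi|,|\nabla_e\varphi'|)$. By Proposition \ref{pro:exp} we can therefore fix $K$ with $\bP(G_y^c)\le2e^{-m}$. Since $T_y,G_y\in\cG$, property \eqref{eq:signs} gives
\begin{equation}\label{eq:reduce}
\bP(T_y)\le2e^{-m}+2^{4dm}\,\bP(T_y\cap G_y\cap P_y).
\end{equation}

Split $\Pi_R\setminus\{0,y_0\}$ according to the parity of $y_1+y_2$, and let $\Pi'$ be one of the two parts. For $y\in\Pi'$, the \emph{block} of $y$ consists of the heights of both surfaces in its column and the states of the edges of $\Gamma_y$. Let $\cR$ be generated by all variables outside these blocks. Given $\cR$, the blocks are independent.

Call $y\in\Pi'$ \emph{admissible} if $\Delta\ge0$ at its outer vertices. This is decided by $\cR$. For admissible $y$, the \emph{maximal state} of $\Gamma_y$ has all edges open except those with an outer endpoint where $\Delta=0$. The latter edges are always closed. Let $O_y$ be the event that $\Gamma_y$ is in its maximal state, and put $o_y=\bP(O_y\mid\cR)$.

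\textbf{The cost of the maximal state.} We claim that for admissible $y$,
\begin{equation}\label{eq:cost}
\bP(G_y\cap P_y\mid\cR)\le e^{Cm}o_y.
\end{equation}
Given $\cR$, a height assignment in the column has probability $Z^{-1}\prod_{e\in\Gamma_y}Q_e(\nabla_e\varphi)Q_e(\nabla_e\varphi')$ for some normalization $Z$. An assignment in $G_y\cap P_y$ is determined by at most $8dm$ integer gradients whose absolute values sum to at most $Km$. There are at most $e^{Cm}$ of them, and $Q_e\le1$. So the left side of \eqref{eq:cost} is at most $e^{Cm}/Z$.

If the left side is not zero, pick one such assignment. At each site $x$ of the column, raise $\varphi_x$ and lower $\varphi_x'$ by
\[
h_x=1+\max_i|k_i|+\sum_{e\ni x}|\nabla_e\varphi'|.
\]
Since $\sum_xh_x^p\le Cm$, the new assignment has probability at least $e^{-Cm}/Z$, by Assumption \ref{ass}a). Consider an edge of direction $i$ that is open in the maximal state. Let $x$ be an endpoint in the column and $x'$ the other endpoint. The new $\Delta$ is positive at both. In terms of the old heights, the new interval $I_{x'}$ contains $\varphi'_{x'}$, and the new interval $I_x$ contains $\varphi'_{x'}\pm k_i$. By \eqref{eq:J}, the new $J_e$ is at least $V_i''(k_i)>0$. Given the new heights, $O_y$ therefore has probability at least $e^{-Cm}$. This proves \eqref{eq:cost}.

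\textbf{Few columns are pivotal.} Let $F$ be the indicator that $v$ and $w$ are in the same cluster. For admissible $y$, let $F^y\ge F$ be its value after $\Gamma_y$ has been put into the maximal state, and set $\zeta_y=\bE[F^y-F\mid\cR]$. The variable $F^y$ does not depend on the block of $y$, and it equals $F$ on $O_y$. Hence $\Cov(F,\one_{O_y}\mid\cR)=o_y\zeta_y$. The indicators $\one_{O_y}$ are conditionally independent, with variances at most $o_y$. Bessel's inequality gives
\[
\sum_{y\text{ admissible}}o_y\zeta_y^2\le\Var(F\mid\cR)\le1.
\]
On $T_y\cap P_y$, the point $y$ is admissible, $F=0$ and $F^y=1$. Together with \eqref{eq:cost}, this shows that
\[
\bP(T_y\cap G_y\cap P_y\mid\cR)\le\min(\zeta_y,e^{Cm}o_y)\le(e^{Cm}o_y\zeta_y^2)^{1/3}
\]
for admissible $y$, while the probability vanishes for the other $y$. By H\"older's inequality, the sum over $\Pi'$ is at most $e^{Cm}R^{4/3}$. In view of \eqref{eq:reduce}, the average in the statement is at most $2R^{-2}+2e^{-m}+e^{Cm}R^{-2/3}$. It remains to choose $A$ large.
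\end{proof}

\subsection{Box averages of independent surfaces do not cross}
From now on $A$ is the constant of Proposition \ref{pro:arms}. In this subsection and the next we assume
\begin{equation}\label{eq:scales}
m\ge2,\qquad 2^{Am}\le R\le2^{2Am},\qquad R\le L/2.
\end{equation}
Let $\lambda_m$ and $\tilde\lambda_m$ be the uniform distributions on $\{0,\dots,m-1\}$ and $\{m,\dots,2m-1\}$. The averages over the two stacked boxes are
\[
X_0=\av_R\varphi^{\lambda_m},\qquad X_1=\av_R\varphi^{\tilde\lambda_m}.
\]
Define $X_0',X_1'$ from $\varphi'$ in the same way, and put $D_i=X_i-X_i'$. The \emph{crossing event}
\[
\mathcal C=\big\{(D_0-k)(D_1-k)<-m^{-2/3}\text{ for some }k\in\Z\big\}
\]
does not depend on the choice of representatives.

\begin{pro}\label{pro:cross}
Under \eqref{eq:scales}, $\PP(\mathcal C)\le Cm^{-N}$ for every $N$.
\end{pro}

\begin{proof}
By Propositions \ref{pro:flat}a) and \ref{pro:exp},
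\begin{equation}\label{eq:crude}
\|\varphi_x-\varphi_0\|_r\le Cm\qquad\text{for all $x$ in the two boxes.}
\end{equation}
So $\max_i|D_i-\Delta_0|\le m^2$ outside an event of probability $Cm^{-r}$. If this bound and $\mathcal C$ hold, then the integer $k$ in the definition of $\mathcal C$ satisfies $|\Delta_0-k|\le m^2$. Under $\bP$, the representatives with difference $\Delta-k$ are chosen with probability $1/(2m^2+1)$. Thus
\begin{equation}\label{eq:level}
\PP(\mathcal C)\le Cm^{-r}+(2m^2+1)\,\bP(D_0D_1<-m^{-2/3}).
\end{equation}

We now work under $\bP$. Consider the bilinear form $B(f,g)=\cov_R(f^{\lambda_m},g^{\tilde\lambda_m})$ and the variables
\[
U=\av_R\big(\Delta^{\lambda_m}\Delta^{\tilde\lambda_m}\big),\qquad O=2B(\varphi,\varphi')+2B(\varphi',\varphi).
\]
Since $B(\Delta,\Delta)=U-D_0D_1$, polarization gives
\begin{equation}\label{eq:polar}
D_0D_1=U+O-B(\varphi+\varphi',\varphi+\varphi').
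\end{equation}
The last term is $\cG$-measurable. By \eqref{eq:signs}, $\bE[\Delta_x\Delta_{x'}\mid\cG]\ge0$ for all $x,x'$, and hence $\bE[D_0D_1\mid\cG]\ge0$. Subtracting \eqref{eq:polar} from its conditional expectation, we find
\begin{equation}\label{eq:key}
-D_0D_1\le\big|U-\bE[U\mid\cG]\big|+\big|O-\bE[O\mid\cG]\big|.
\end{equation}

The overlap $O$ depends only on the two independent gradient configurations. By Proposition \ref{pro:flat}b), the second term of \eqref{eq:key} has $L^r$-norm at most $C/m$.

For the first term, note that $U$ is an average of products $\Delta_v\Delta_w$ with $v,w$ in a common column. Let $v',w'$ be another such pair, in the column over $y$. By \eqref{eq:signs}, $\Delta_v\Delta_w$ is $\cG$-measurable on the event that $v$ and $w$ are in the same cluster. Otherwise it has conditional mean zero, and it is conditionally orthogonal to $\Delta_{v'}\Delta_{w'}$ unless each of the two clusters contains one of $v',w'$. Therefore
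\[
\Cov(\Delta_v\Delta_w,\Delta_{v'}\Delta_{w'}\mid\cG)\le|\Delta_v\Delta_w\Delta_{v'}\Delta_{w'}|\,\one_{T_y(v,w)}.
\]
By \eqref{eq:crude}, each of the four factors has $L^8(\bP)$-norm at most $Cm^2$. Average over both pairs, and apply the Cauchy--Schwarz inequality and Proposition \ref{pro:arms}. This gives
\[
\bE\big|U-\bE[U\mid\cG]\big|^2\le Cm^8e^{-m/2}.
\]
Markov's inequality in \eqref{eq:key} now yields $\bP(D_0D_1<-m^{-2/3})\le Cm^{10}e^{-m/2}+Cm^{-r/3}$. Insert this into \eqref{eq:level} with $r$ large.
\end{proof}

\subsection{Non-crossing ties the increments to the slope}
\begin{pro}\label{pro:rot}
Under \eqref{eq:scales},
\[
\|X_1-X_0-mu_3\|_r^r\le C\big(\dist(mu_3,\Z)+m^{-1/6}\big).
\]
\end{pro}

\begin{proof}
Let $n$ be an integer nearest to $mu_3$. Put $Y=X_1-X_0-n$ and $\delta=\E Y=mu_3-n$. For $t\in[0,1)$ define
\[
N_+(t)=\#\{k\in\Z:X_0<t+k\le X_1-n\},\qquad N_-(t)=\#\{k\in\Z:X_1-n<t+k\le X_0\},
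\]
and let $a_\pm(t)=\E N_\pm(t)$. Writing $\fr$ for the fractional part, we have
\[
N_+(t)-N_-(t)=\lfloor X_1-n-t\rfloor-\lfloor X_0-t\rfloor=Y-\fr(X_1-t)+\fr(X_0-t).
\]
The two fractional parts are functions on $\Omega/\Z$, and one is a translate of the other. They have the same law, so
\begin{equation}\label{eq:flux}
a_+(t)-a_-(t)=\delta\qquad\text{for every }t.
\end{equation}

By independence of the two surfaces,
\begin{align*}
\int_0^1a_+a_-\,dt&=\E\sum_{k\in\Z}\operatorname{Leb}\big((X_0,X_1-n]\cap(X_1'-n+k,X_0'+k]\big)\\
&\le\E\sum_{k\in\Z}\min\big((k-D_0)_+,(D_1-k)_+\big).
\end{align*}
Outside $\mathcal C$ we have $|D_1-D_0|\le2$. Otherwise an integer nearest to the midpoint of $D_0$ and $D_1$ would give a product below $-3/4<-m^{-2/3}$. So outside $\mathcal C$ the last sum has at most two nonzero terms, each at most $m^{-1/3}$. On $\mathcal C$ we bound it by $(|D_1-D_0|+1)^2$, and use \eqref{eq:crude} and Proposition \ref{pro:cross}. Altogether $\int_0^1a_+a_-\,dt\le Cm^{-1/3}$. With \eqref{eq:flux} this gives
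\[
\E|Y|=\int_0^1(a_++a_-)\,dt=\int_0^1\sqrt{\delta^2+4a_+a_-}\,dt\le|\delta|+Cm^{-1/6}.
\]
Finally, $D_1-D_0$ is the difference of two independent copies of $Y$. By Jensen's inequality,
\[
\E|Y-\delta|^r\le\E|D_1-D_0|^r\le2^r\,\E|Y|+\E\big[|D_1-D_0|^r\one_{\mathcal C}\big].
\]
The last term is at most $C/m$, again by \eqref{eq:crude} and Proposition \ref{pro:cross}.
\end{proof}

\subsection{Averages over flat boxes have summable increments}\label{sub:sum}
We first choose the thicknesses of the boxes.

\begin{lemma}\label{lem:cf}
For every $\alpha\in\R$ there are integers $m_j\in(2^{j-1},2^j]$, $j\ge1$, such that $\sum_j\dist(m_j\alpha,\Z)^a\le C_a$ for all $a>0$. The constant $C_a$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
The continued fraction denominators $1=q_0\le q_1<q_2<\cdots$ of $\alpha$ satisfy $q_{k+2}\ge2q_k$ and $\dist(q_k\alpha,\Z)\le1/q_{k+1}$. For rational $\alpha$ we let the last denominator be followed by $\infty$. If $q_k\le2^j<q_{k+1}$, set $m_j=q_k\lfloor2^j/q_k\rfloor$. Then $\dist(m_j\alpha,\Z)\le2^j/(q_kq_{k+1})$. The indices $j$ belonging to a given $k$ thus contribute at most $q_k^{-a}/(1-2^{-a})$, and this is summable in $k$.
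\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Put $\psi_x=\varphi_x-u\cdot x$. By translation invariance, the triangle inequality and a relabeling of the directions $3,\dots,d$, it suffices to treat $x=(y,z)$. By periodicity we may assume $y\in\Pi_L$.

Let $R_j=2^{A2^j}$. If $L<2R_1$, the claim follows from Proposition \ref{pro:exp}. Otherwise let $\ell$ be the largest index with $R_\ell\le L/2$. Take $m_j$ from Lemma \ref{lem:cf} with $\alpha=u_3$. Then $(m_j,R_j)$ satisfies \eqref{eq:scales} for $j\le\ell$, and $\log L\le Cm_\ell$. The numbers
\[
\varepsilon_j=\big(\dist(m_ju_3,\Z)+m_j^{-1/6}\big)^{1/r}\in[m_j^{-1},2]\qquad\text{satisfy}\qquad\sum_j\varepsilon_j^{1/3}\le C.
\]
Write $[R,\rho]=\av_R\psi^\rho$ and $\tau_j=\lambda_{m_j}*\lambda_{m_j}$. The averages that take the place of the spherical averages of \cite{HeKu24} are $Z_j=[R_j,\tau_j]$.

\textbf{Moving in the third direction.} With $\delta_k$ the unit mass at $k$, we have the identity
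\[
\tau_j*\delta_1-\tau_j=(\tilde\lambda_{m_j}-\lambda_{m_j})/m_j.
\]
Proposition \ref{pro:rot} therefore gives
\begin{equation}\label{eq:step}
\big\|[R,\tau_j*\delta_1]-[R,\tau_j]\big\|_r\le C\varepsilon_j/m_j
\end{equation}
for $R=R_j$. Tiling by translates extends this to all multiples $R$ of $R_j$. Adding translates of \eqref{eq:step} and averaging, we get for such $R$ and every probability vector $\rho$ on $\{0,\dots,W\}$,
\begin{equation}\label{eq:smooth}
\big\|[R,\tau_j*\rho]-[R,\tau_j]\big\|_r\le CW\varepsilon_j/m_j.
\end{equation}

\textbf{From one scale to the next.} Let $j<\ell$ and $W=\lceil m_j\varepsilon_j^{-2/3}\rceil$. We pass from $Z_j$ to $Z_{j+1}$ along
\[
[R_j,\tau_j],\quad[R_j,\tau_j*\lambda_W],\quad[R_{j+1},\tau_j*\lambda_W],\quad[R_{j+1},\tau_j],\quad[R_{j+1},\tau_j*\tau_{j+1}],\quad[R_{j+1},\tau_{j+1}].
\]
By \eqref{eq:smooth}, the first and third differences have norm at most $C\varepsilon_j^{1/3}$, the fourth at most $C\varepsilon_j$, and the fifth at most $C\varepsilon_{j+1}$. For the second, note that $|\tau_j*\lambda_W|\le W^{-1/2}$ and that this vector is supported on at most $3m_j^2\le L$ consecutive integers. By Proposition \ref{pro:flat}a), the second difference has norm at most $C(W^{-1}\log R_{j+1})^{1/2}\le C\varepsilon_j^{1/3}$. Hence
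\[
\|Z_{j+1}-Z_j\|_r\le C\big(\varepsilon_j^{1/3}+\varepsilon_{j+1}^{1/3}\big).
\]
Proposition \ref{pro:exp} gives $\|Z_1-\psi_0\|_r\le C$. Summing over $j$, we obtain $\|Z_\ell-\psi_0\|_r\le C$.

\textbf{The last scale.} Let $Z(x)$ be the average of $\psi$ with the weights of $Z_\ell$ translated by $x$. By translation invariance, $\|Z(x)-\psi_x\|_r\le C$ for all $x$. Proposition \ref{pro:flat}a) with $R=L$, averaged over translates, gives
\[
\|Z(y,0)-Z(0,0)\|_r\le C(m_\ell^{-1}\log L)^{1/2}\le C.
\]
By \eqref{eq:step}, $\|Z(y,z)-Z(y,0)\|_r\le C|z|/m_\ell\le C|z|/\log L$. Adding these bounds proves the theorem.
\end{proof}

\subsection{The limiting average pins the surface at infinity}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $u_i=\lfloor Ls_i\rfloor/L$. By Proposition \ref{pro:exp} the measures $\nu_{L,u}$ are tight. Let $\bar\nu$ be a limit point as $L\to\infty$. It is translation invariant, and it is a GGM because the kernels $\gamma_\Lambda$ are local. Put $\eta_x=\varphi_x-\varphi_0-s\cdot x$. Theorem \ref{thm:torus} and Fatou's lemma give $\sup_x\|\eta_x\|_{L^r(\bar\nu)}<\infty$ for every $r$.

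The variables $\chi_n=\varphi_0-H_n=-|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\eta_x$ are therefore bounded in every $L^r(\bar\nu)$. Since $\eta_x\circ\theta_v=\eta_{x+v}-\eta_v$, we have
\[
\chi_n\circ\theta_v-\chi_n=\eta_v-|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}(\eta_{x+v}-\eta_x).
\]
Only $O(n^{d-1})$ terms of the last sum survive cancellation, so the right side tends to $\eta_v$ in $L^2$. A weak $L^2$-limit point $\chi$ of $(\chi_n)$ thus lies in every $L^r(\bar\nu)$ and satisfies
\begin{equation}\label{eq:cob}
\varphi_v-\varphi_0-s\cdot v=\chi\circ\theta_v-\chi\qquad\text{almost surely, for all }v\in\Z^d.
\end{equation}

Almost every ergodic component of $\bar\nu$ inherits \eqref{eq:cob} and the finiteness of all moments of $\chi$. Almost every component is also a GGM: the component of a configuration is the limit of its empirical measures, which resampling in a finite set does not change. Fix a component $\nu$ with these properties, and subtract a constant from $\chi$ so that $\nu(\chi)=0$. By \eqref{eq:cob}, $\nu$ has slope $s$.

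a) Averaging \eqref{eq:cob} over $\Lambda_n$ and applying the ergodic theorem gives $H_n-\varphi_0\to-\chi$ almost surely and in every $L^r(\nu)$. By its definition, $H$ is tail-measurable and follows shifts of the heights. So it is an HOV, and $H=\varphi_0-\chi$ almost surely.

b) By Theorem \ref{thm:pin}, $\mu^H$ is a Gibbs measure with gradient law $\nu$, so $s$ is localized. The moment bound follows from
\[
\varphi_x-\lfloor H\rfloor-s\cdot x=\chi\circ\theta_x+\fr(H).
\]

c) By \eqref{eq:cob}, $H\circ\theta_v=\varphi_v-\chi\circ\theta_v=H+s\cdot v$. The law of $H$ under $\mu^H$ is the law of $\fr(H)$ under $\nu$. It is therefore invariant under rotation by each $s_i$ modulo one. If $s\notin\Z^d$ it is not a point mass, and if some $s_i$ is irrational it is uniform. Every Gibbs measure is a mixture of extreme ones, and these are tail trivial \cite[Chapter 7]{Ge11}. So $H$ is almost surely constant in each extreme component, which proves the remaining assertions.
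\end{proof}

\section{Applications}\label{sec:app}
Assumption \ref{ass}a) is immediate in the examples below, so we only check b). The parameter $\beta>0$ is arbitrary and may depend on the direction.

\subsection{SOS model}
For $V_i(k)=\beta|k|$ we have
\[
\hat Q_i(\xi)=\frac{\sinh\beta}{\cosh\beta-\cos\xi}>0.
\]
Thus the SOS model on $\Z^d$, $d\ge3$, is localized at every temperature for every slope with two vanishing coordinates. At high temperature an isolated plane is delocalized \cite{FrSp81}. Theorem \ref{thm:main} shows that an arbitrarily weak coupling localizes a stack of such planes, at any prescribed mean spacing.

\subsection{Discrete Gaussian model and intermediate powers}
For $V_i(k)=\beta k^2$, Poisson summation gives
\[
\hat Q_i(\xi)=\sqrt{\pi/\beta}\,\sum_{n\in\Z}e^{-(\xi+2\pi n)^2/(4\beta)}>0.
\]
Here the kernels $\gamma_\Lambda$ are also invariant under $\varphi_x\mapsto\varphi_x+n\cdot x$ for $n\in\Z^d$, because the resulting linear terms in the energy telescope. Hence every slope with two \emph{integer} coordinates is localized at all temperatures.

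For $1<p<2$ the function $t\mapsto e^{-\beta t^{p/2}}$ is completely monotone. So $e^{-\beta|k|^p}$ is a mixture of Gaussian weights and has a positive Fourier transform. Theorems \ref{thm:torus} and \ref{thm:main} therefore cover all interactions $\beta|k|^p$ with $1\le p\le2$.

\section{Appendix}
\subsection{Proof of Lemma \ref{lem:GD}}
We adapt the argument of \cite{FSS76}. For $i=1,2$ the weight $Q_i$ decays exponentially and $\hat Q_i$ is positive on $\R$. So $\log\hat Q_i$ is analytic in a strip around $\R$ and real on $\R$. By Taylor's formula there are $a_0,C_0>0$ such that
\begin{equation}\label{eq:strip}
e^{-C_0a^2}\,|\hat Q_i(\xi+\mathrm{i}a)|\le\hat Q_i(\xi)\qquad\text{for }\xi\in\R,\ |a|\le a_0.
\end{equation}
For $\varepsilon>0$ and a field $a=(a_e)$ supported on the directions $1,2$ with $|a_e|\le a_0$, define
\[
Z_\varepsilon(a)=\sum_{\varphi\in\Omega_{L,u}}\ \prod_eQ_e(\nabla_e\varphi)\,e^{a_e\nabla_e\varphi-C_0a_e^2}\prod_{y\in\Pi_L}e^{-\varepsilon\varphi_{(y,0)}^2}.
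\]

Cut the torus into two mirror halves along a set $\Gamma$ of edges of direction $i\in\{1,2\}$. Since $u_i=0$ and $Q_i$ is even, the reflection preserves $\Omega_{L,u}$ and all factors that do not involve $a$. We can write $Z_\varepsilon(a)=\langle F,K_aG\rangle$. Here $F,G\in\ell^1(\Z^\Gamma)$ are the partition functions of the halves, given the heights at the endpoints of $\Gamma$. The operator $K_a$ is the tensor product over $e\in\Gamma$ of the convolutions with $Q_i(k)e^{\pm a_ek-C_0a_e^2}$. By \eqref{eq:strip}, its Fourier multiplier is bounded in modulus by that of $K_0$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
Z_\varepsilon(a)^2\le\langle F,K_0F\rangle\langle G,K_0G\rangle=Z_\varepsilon(a')Z_\varepsilon(a'').
\]
The fields $a',a''$ vanish on $\Gamma$. Each agrees with $a$ on one half and is the mirror image on the other, with a change of sign on edges whose orientation is reversed.

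Now fix $a$ and consider the finitely many fields supported on the directions $1,2$ with values in $\{0\}\cup\{\pm a_e\}_e$. Among the maximizers of $Z_\varepsilon$ choose one with the smallest support. If it were nonzero, cut through an edge of its support. Both resulting fields would be maximizers, and one would have smaller support. Hence $Z_\varepsilon(a)\le Z_\varepsilon(0)$.

Divide both sides by $\sum_ne^{-\varepsilon L^2n^2}$ and sum first over the additive constant. By Poisson summation, the factor multiplying each gradient configuration is at most $1$ and tends to $1$ as $\varepsilon\downarrow0$. Dominated convergence gives
\[
\E\exp\Big(\sum_ea_e\nabla_e\varphi\Big)\le\exp\Big(C_0\sum_ea_e^2\Big).
\]
Given any nonzero coefficients, rescale them so that $\sum_ea_e^2=a_0^2$, and apply this bound to $\pm a$. The lemma follows.\qed

\subsection{Proof of Theorem \ref{thm:pin}}
Resampling in a finite set $\Lambda$ leaves $H$ unchanged and commutes with the addition of constants. It therefore commutes with the map $\varphi\mapsto\varphi-\lfloor H(\varphi)\rfloor$. As $\nu$ is invariant under $\gamma_\Lambda$, so is its image $\mu^H$. The map does not change gradients, so $\mu^H$ has gradient law $\nu$.\qed

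\begin{thebibliography}{99}
\bibitem{AGP26} A. Adhikari, R. Gheissari and R. Peled, On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces, arXiv:2609.01499 (2026).
\bibitem{AhDa78} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{AKN87} M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987).
\bibitem{Ba88} V. Bangert, Mather sets for twist maps and geodesics on tori, \emph{Dynamics Reported} 1 (1988).
\bibitem{BFL82} J. Bricmont, J.-R. Fontaine and J. L. Lebowitz, Surface tension, percolation, and roughening, \emph{J. Stat. Phys.} 29 (1982).
\bibitem{Ce15} R. Cerf, A lower bound on the two-arms exponent for critical percolation on the lattice, \emph{Ann. Probab.} 43 (2015).
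\bibitem{Ch15} S. Chatterjee, Absence of replica symmetry breaking in the random field Ising model, \emph{Comm. Math. Phys.} 337 (2015).
\bibitem{EdSo88} R. G. Edwards and A. D. Sokal, Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm, \emph{Phys. Rev. D} 38 (1988).
\bibitem{FSS76} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{FrSp81} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{FuSp97} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem{Ge11} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.
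\bibitem{GoMa82} M. G\"opfert and G. Mack, Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant, \emph{Comm. Math. Phys.} 82 (1982).
\bibitem{HeKu24} F. Henning and C. K\"ulske, Height-offset variables and pinning at infinity for gradient Gibbs measures on trees, arXiv:2411.13465 (2024).
\bibitem{LaOt24} P. Lammers and S. Ott, Delocalisation and absolute-value-FKG in the solid-on-solid model, \emph{Probab. Theory Related Fields} 188 (2024).
\bibitem{LaTo24} P. Lammers and F. Toninelli, Height function localisation on trees, \emph{Combin. Probab. Comput.} 33 (2024).
\bibitem{Mu03} K. Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.
\bibitem{Sh05} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304 (2005).
\bibitem{ShVi07} S. Shlosman and Y. Vignaud, Dobrushin interfaces via reflection positivity, \emph{Comm. Math. Phys.} 276 (2007).
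\bibitem{Ve06} Y. Velenik, Localization and delocalization of random interfaces, \emph{Probab. Surv.} 3 (2006).
\end{thebibliography}
\end{document}
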